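\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\X}{\mathscr X}
\newcommand{\Y}{\mathscr Y}
\newcommand{\BB}{\mathscr B}
\newcommand{\ch}{\mathbb{CH}}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\STop}{STop}
\DeclareMathOperator{\Des}{Des}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\holim}{holim}

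\begin{document}

\title[Condensed Topological Stacks]{Condensed Topological Stacks: Proper Descent for Lie $n$-Groupoids and its Failure for Topological Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The stack of any Lie $n$-groupoid, finite dimensional or Banach, is shown to satisfy descent along all surjections of compact Hausdorff spaces. Such stacks therefore embed fully faithfully into condensed stacks, and their compactly generated and condensed mapping stacks agree. In contrast, descent fails for the stack of bundles whose fiber is a compact topological manifold of dimension at least five, if the dimension is odd or the boundary is nonempty. In particular, there is a completely regular map of compact metric spaces with fiber $S^5$ which is not locally trivial, so the theorem of Dyer and Hamstrom does not extend to infinite dimensional bases. It is also shown that classical topological stacks are neither complete nor Cartesian closed.
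\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper asks which topological stacks are already condensed stacks. We prove that the stacks of Lie groupoids are, in every categorical degree, and that the stack of topological manifolds is not.

Classically, topological stacks are glued along open covers. Behrang Noohi proved that a mapping stack is topological when its source has a compact presentation \cite{No}. David Carchedi then obtained a complete and Cartesian closed bicategory, that of compactly generated stacks, by testing stacks on compact Hausdorff spaces only \cite{Ca}. He left undecided whether the classical bicategory really lacks these two properties. We will see that it does, so some change of setting is needed.

The condensed mathematics of Dustin Clausen and Peter Scholze \cite{CS} makes a more drastic change. The test spaces are again the compact Hausdorff ones, but now every surjection is a cover. The gain is that quotients and gluings of compact spaces remain colimits among stacks. The danger is that a topological groupoid may acquire new principal bundles which are not locally trivial, and hence new maps into its stack. The two theories have the same mapping stacks into $\X$ exactly when $\X$ satisfies descent along surjections, which we call \emph{proper descent}. In algebraic geometry, the corresponding comparison between the \'etale and flat topologies was carried out for higher Artin stacks by Bertrand To\"en \cite{To}.

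Several cases of proper descent are known. For Lie groups it amounts to the cross section theorems of Andrew Gleason \cite{Gl} and Richard Palais \cite{Pa}, and for Banach spaces to a selection theorem of Ernest Michael \cite{Mi}. The comparison of condensed cohomology with sheaf cohomology for the coefficients $\Z$ and $\R$ is in \cite[Lecture III]{CS}. Peter Haine's descent theorem \cite{Ha} covers discrete nonabelian coefficients. For recent uses of condensed objects as homotopy types, see \cite{Cl,Ma}. On the other hand, the fields of Hilbert spaces constructed by Jacques Dixmier and Adrien Douady \cite{DD} show that descent can fail for a contractible Polish group.

For homeomorphism groups the question is an old one in a different language. A map $E\to S$ of compact metric spaces is \emph{completely regular} if, for each $s\in S$ and $\varepsilon>0$, every fiber sufficiently near $E_s$ is homeomorphic to $E_s$ by a map moving points less than $\varepsilon$. Eldon Dyer and Mary-Elizabeth Hamstrom proved in 1958 that such a map is a fiber bundle, provided that the homeomorphism group of the fiber is locally contractible and $S$ is finite dimensional \cite{DH}. The first condition holds for all compact manifolds \cite{EK}. The second can be dropped when the fiber is a one dimensional polyhedron \cite{RSS}, whereas Hilbert cube fibers behave badly over infinite dimensional bases \cite{TW}. To our knowledge, it has remained open whether it can be dropped for compact manifold fibers. We show that it cannot.

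\subsection{Why Does Smoothness Matter?}

Let $U\to S$ be a surjection of compact Hausdorff spaces and let $c:U\times_SU\to G$ be a cocycle with values in a topological group. Descent asks that $c$ be a coboundary locally on $S$. Over a single point of $S$ this is easy to arrange, by choosing a base point in the fiber. The difficulty lies in interpolating between the solutions over different points.

If $G$ is a Lie group, one interpolates by taking convex combinations in a chart. This turns an error of size $\varepsilon$ into one of size $\varepsilon^2$, \emph{however many} solutions are combined, so the process can be iterated. Solving on fibers and patching by a partition of unity is the method used for real coefficients in \cite[Theorem 3.3]{CS}. Quadratically convergent averaging goes back to Karsten Grove, Hermann Karcher and Ernst Ruh \cite{GKR}, and Giorgio Trentinaglia has used it for groupoids with Haar systems \cite{Tr}. We combine these two ideas with horn filling to treat all higher Lie groupoids.

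If $G$ is a homeomorphism group, one can interpolate by local contractibility, but some control is lost for each dimension of $S$. We show that this loss cannot be avoided. Tadayuki Watanabe has constructed nontrivial smooth disk bundles by modifying a trivial bundle inside linked handlebodies, one for each vertex of a trivalent graph \cite{Wa}. For a long thin graph all the handlebodies can be made small, and then the whole structure group is close to the identity. If such a bundle had a topological trivialization close to the identity, the two ends of the graph could be separated from each other. Smoothing theory would then force Watanabe's class to vanish.

\subsection{Organization and Main Results}

Section \ref{sec:top} discusses the Grothendieck topologies involved. It begins by settling the question left open in \cite{Ca}:

\begin{thm}
The bicategory of topological stacks is neither complete nor Cartesian closed.
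\end{thm}

(See Theorem \ref{thm:notcc}.)

Section \ref{sec:smooth} proves the first main result:

\begin{thm}
Let $\X$ be the stack on compact Hausdorff spaces presented by a finite dimensional or Banach Lie $n$-groupoid, with $n<\infty$. Then $\X$ satisfies proper descent. For every $n$-stack $\Y$, the mapping stack $\Map(\Y,\X)$ agrees with the one formed in condensed stacks.
\end{thm}

(See Theorem \ref{thm:descent} and Corollary \ref{cor:map}.)

We deduce a gluing theorem for mapping stacks with no cofibration hypothesis, and a cross section theorem for Lie groupoids. We also check that bundles of closed smooth manifolds satisfy proper descent.

Section \ref{sec:man} proves the second main result:

\begin{thm}
Let $M$ be a nonempty compact topological manifold of dimension $d\ge5$. Suppose that $d$ is odd or that $\partial M\neq\emptyset$. Then the stack $\BB\Homeo(M)$ of fiber bundles with fiber $M$ does not satisfy proper descent. Moreover, there is a completely regular map of compact metric spaces, with all fibers homeomorphic to $M$, which is not locally trivial.
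\end{thm}

(See Theorem \ref{thm:fail}.)

Appendix \ref{app:lie} reviews Lie $n$-groupoids. Appendix \ref{app:man} states the results from the topology of manifolds on which Section \ref{sec:man} relies.

\section{Topological Stacks and Their Topologies}\label{sec:top}

Throughout, compact spaces are Hausdorff and maps are continuous. We write $\BB G$ for the stack of locally trivial principal $G$-bundles.

\subsection{The Open Cover Topology}

A \textbf{topological stack} is a stack for the open cover topology which receives a representable epimorphism from a space. The next theorem holds both over all spaces and over compactly generated Hausdorff spaces.

\begin{thm}\label{thm:notcc}
The stack $\prod_\N\BB(\Z/2)\simeq\Map(\N,\BB(\Z/2))$ is not topological. Consequently, the bicategory of topological stacks has neither all countable products nor all exponentials.
\end{thm}

\begin{proof}
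Spaces are topological stacks. A product or exponential among topological stacks therefore has the same points over every space as the one formed among all stacks. So the second assertion follows from the first.

A map from a space to $\prod_\N\BB(\Z/2)$ is a sequence of double covers. Suppose that such a map from a space $X$ is an epimorphism, and let $\kappa\ge|X|$ be an infinite cardinal. Call a double cover \emph{small} if it is trivialized by an open cover with at most $\kappa$ members. Double covers of $X$ and their pullbacks are small. Hence, for any sequence of double covers of a space $T$, each point of $T$ has a neighborhood over which all of them are small.

Choose a set $I$ with $|I|>\kappa$ and put $\tilde L=[-1,1]^I\setminus\{0\}$ and $L=\tilde L/\pm1$. We claim that $\tilde L\to L$ is not small. Otherwise $\tilde L$ is covered by at most $\kappa$ open sets $O$ with $O\cap-O=\emptyset$. In each $O$ choose a maximal disjoint family of basic open sets of the cube. It is countable, by the countable chain condition, and its union is dense in $O$. Thus membership in the closure $\overline O$ depends on countably many coordinates. Some coordinate $\alpha\in I$ is used by none of the sets $O$. The corresponding basis vector $e_\alpha$ lies in some $O$, and so $-e_\alpha\in\overline O$. This is impossible, since $-O$ is a neighborhood of $-e_\alpha$ disjoint from $O$.

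Let $T=(\N\times L)\cup\{\infty\}$, where a neighborhood of $\infty$ contains all but finitely many copies of $L$. This space is Hausdorff. It is compactly generated, because $L$ is locally compact and a set meeting infinitely many copies contains a sequence tending to $\infty$. Let the $i$-th double cover of $T$ be $\tilde L$ over the $i$-th copy and trivial elsewhere. There is no neighborhood of $\infty$ over which all of these are small.
\end{proof}

\subsection{The Proper Topology}

Let $\ch$ be the category of compact spaces. Its open cover topology is generated by finite families of closed subsets whose interiors cover. From now on, an \textbf{$n$-stack} is a sheaf of $n$-truncated spaces on this site, with $n$ finite.\footnote{Questions of size are handled by passing to a larger universe.} By \cite[Section 4]{Ca}, restriction to $\ch$ identifies compactly generated stacks with a full sub-bicategory of $1$-stacks, closed under limits and mapping stacks.

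\begin{dfn}
The \textbf{proper topology} on $\ch$ is generated by the finite jointly surjective families. An $n$-stack is \textbf{condensed}, or satisfies \textbf{proper descent}, if it is a sheaf for this topology. We write $\Y^\natural$ for the sheafification of $\Y$ in the proper topology.
\end{dfn}

Every compact space is a quotient of a profinite one. We use two standard properties of a profinite space $T$:
\begin{itemize}
\item[(P1)] Maps from $T$ lift along any map which has local sections.
\item[(P2)] A map from a nonempty closed subset of $T$ to a metric space extends to $T$.
\end{itemize}
The first holds because open covers of $T$ are refined by finite clopen partitions. For the second, approximate the map by locally constant maps into its compact image, subordinate to successively finer partitions, and extend these partitions to $T$ one after another.

For a surjection $U\to S$, let $U_k$ be the space of $(k+1)$-tuples of points of $U$ lying in a common fiber, and put $U_{-1}=S$. The face map $d_i$ omits the $i$-th entry. For $K\subseteq S$, we write $U_k|K$ for the part over $K$. If $U$ is profinite, then so is $U_k$ for $k\ge0$.

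\begin{lem}\label{lem:crit}
An $n$-stack $\X$ is condensed if and only if $\X(S)\to\holim\X(U_\bullet)$ is an equivalence for every surjection $U\to S$ with $U$ profinite.
\end{lem}

\begin{proof}
The condition is clearly necessary. If it holds, then $\X$ restricts to a sheaf for the proper topology on profinite spaces. These form a basis of that topology, so the restriction extends to a condensed $n$-stack $\X'$ by right Kan extension \cite[Appendix A]{Ao}. The map $\X\to\X'$ is an equivalence, since both sides send $S$ to $\holim\X(U_\bullet)$.
\end{proof}

A \textbf{cocycle} with values in a topological group $G$ is a map $c:U_1\to G$ with $c(u,u')c(u',u'')=c(u,u'')$.

\begin{cor}\label{cor:cocycle}
The stack $\BB G$ is condensed if and only if, for every surjection $U\to S$ of compact spaces and every cocycle $c$, each point of $S$ has a closed neighborhood $K$ with a map $b:U|K\to G$ such that
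\begin{equation}\label{eq:cobound}
b(u')=b(u)c(u,u').
\end{equation}
It suffices to consider profinite $U$.
\end{cor}

\begin{proof}
Morphisms of bundles descend because $U\to S$ is a quotient map. Cocycles are the descent data on the trivial bundle, and every bundle over a profinite space is trivial. A cocycle comes from a bundle on $S$ exactly when local solutions $b_i$ of \eqref{eq:cobound} exist, in which case the maps $b_ib_j^{-1}$ descend to its transition functions.
\end{proof}

\section{Proper Descent for Smooth Stacks}\label{sec:smooth}

Let $X$ be a Lie $n$-groupoid (Definition \ref{dfn:lie}). For compact $T$, let $C(T,X)$ be the simplicial set of maps from $T$ to the spaces $X_j$. Let $[X]$ be the $n$-stack obtained from $T\mapsto C(T,X)$ by $n$-truncating and sheafifying. For $n=1$, this is the restriction to $\ch$ of the topological stack of continuous principal $X$-bundles.

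If $T$ is profinite, then $C(T,X)$ is an $n$-truncated Kan complex, by (P1). As this construction turns finite disjoint unions into products, sheafification does not alter it:
\begin{equation}\label{eq:prof}
[X](T)\simeq C(T,X)\qquad\text{for profinite }T.
\end{equation}

\subsection{Extending Cones}

Fix a surjection $U\to S$ with $U$ profinite, and an integer $m\ge0$. Identify the join $\Delta^m\star\Delta^k$ with $\Delta^{m+k+1}$. We write $e_0,\dots,e_m$ for the faces omitting a vertex of $\Delta^m$, and $\partial_0,\dots,\partial_k$ for those omitting a vertex of $\Delta^k$.

\begin{prop}\label{prop:cone}
Suppose we are given maps
$$g_k:U_k\to\Hom(\partial\Delta^m\star\Delta^k,X),\qquad k\ge-1,$$
compatible with the face maps in $k$. Then each $s\in S$ has a closed neighborhood $K$ over which they lift to compatible maps
$$y_k:U_k|K\to\Hom(\Delta^m\star\Delta^k,X),\qquad k\ge-1.$$
\end{prop}

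\begin{proof}
Put $N=n+1$. It is enough to find $y=(y_0,\dots,y_N)$ satisfying
\begin{equation}\label{eq:sys}
e_jy_k=e_jg_k\quad(0\le k\le N),\qquad\partial_iy_k=y_{k-1}d_i\quad(1\le k\le N).
\end{equation}
Indeed, the map $\partial_0y_0$ is then constant on the fibers of $U\to S$, so it descends to $y_{-1}$. For $k>N$ the equations prescribe the whole boundary of $y_k(u)$, which has a unique and continuous filler by Lemma \ref{lem:est}(a).

Give each $X_j$ a metric as in Appendix \ref{app:lie}. For any family of maps $y$, its \emph{defect} is the largest distance between the two sides of an equation in \eqref{eq:sys}.

\emph{Step 1: solutions over a point.} Let $t\in S$ and choose $\omega\in U$ over $t$. For a tuple $u\in U_k|t$, let $\omega u\in U_{k+1}|t$ be the tuple with $\omega$ placed in front. When $k=-1$, we read $u$ as the empty tuple. We construct maps $z_k:U_k|t\to X_{m+k+2}$, for $-1\le k\le N-1$, such that
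\begin{equation}\label{eq:horn}
e_jz_k(u)=e_jg_{k+1}(\omega u),\qquad\partial_{i+1}z_k(u)=z_{k-1}(d_iu)\quad(0\le i\le k).
\end{equation}
These conditions prescribe every face except $\partial_0$. By induction on $k$, the prescribed faces agree on their intersections, so they form a horn. By (P1), these horns can be filled continuously in $u$.

The maps $y^t_k=\partial_0z_k$ satisfy the required identities for $k\le N-1$, since $\partial_i\partial_0=\partial_0\partial_{i+1}$. Lemma \ref{lem:est}(a) supplies $y_N^t$. Thus $y^t$ solves \eqref{eq:sys} over $t$.

Apply this to $t=s$ and extend the result by (P2), obtaining a family $y^\circ$ over $S$ which is exact over $s$. For each $u\in U_k$ with $0\le k\le N$, choose a chart $\kappa_u$ around $y_k^\circ(u)$, and also a chart around each $e_jy^\circ_k(u)$. We take these choices to be locally constant in $u$, so there are finitely many. Choose $K$ so small that $\partial_iy^\circ_k(u)$ lies in the domain of $\kappa_{d_iu}$ for all $u$ over $K$.

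Lemma \ref{lem:est} now applies to finitely many compact sets, namely the images under $y^\circ$ of the pieces on which all the choices are constant, and their faces. Below, $C$ denotes various constants derived from that lemma, and $\rho>0$ is so small that all the points considered lie in its range of validity. Neither needs to be changed when $K$ is shrunk further.

\emph{Step 2: nearby solutions over a point.} Let $y$ be a family over $K$ within $\rho$ of $y^\circ$, with defect at most $\varepsilon$, where $0<\varepsilon\le\rho$. We claim that for each $t\in K$ the solution $y^t$ can be chosen within $C\varepsilon$ of $y$.

We arrange by induction that $z_k(u)$ is within $C\varepsilon$ of $y_{k+1}(\omega u)$. By the inductive hypothesis and the bound on the defect, the faces prescribed in \eqref{eq:horn} are within $C\varepsilon$ of those of $y_{k+1}(\omega u)$. Lemma \ref{lem:est}(b) gives a filler within $C\varepsilon$ of that simplex. The horn map has a local section through this filler, and $U_k|t$ is profinite. So the fillers can be chosen continuously in $u$, at the cost of doubling $C$.

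For $0\le k\le N-1$, it follows that $y_k^t(u)$ is within $C\varepsilon$ of $\partial_0y_{k+1}(\omega u)$, and hence of $y_k(u)$. In the top degree, the faces of $y_N^t(u)$ are then within $C\varepsilon$ of those of $y_N(u)$. Horn fillers are unique in this degree, so Lemma \ref{lem:est}(b) gives the same estimate for $y_N^t$.

\emph{Step 3: patching.} Extend each $y^t$ by (P2). The maps $U_k\to S$ are closed, so over some neighborhood $O_t$ of $t$ the extension is within $C\varepsilon$ of $y$ and has defect less than $\varepsilon^2$. Choose finitely many sets $O_{t_a}$ covering $K$, and a subordinate partition of unity $(\varphi_a)$ on $K$. For $u$ over $t$, define
$$y'_k(u)=\kappa_u^{-1}\Big(\sum_a\varphi_a(t)\,\kappa_u\big(y_k^{t_a}(u)\big)\Big).$$
This is continuous and lies within $C\varepsilon$ of $y_k(u)$.

The points being averaged lie within $C\varepsilon$ of one another. By Lemma \ref{lem:est}(c), the face $\partial_iy'_k(u)$ is within $C\varepsilon^2$ of the average of the points $\partial_iy_k^{t_a}(u)$ in the chart $\kappa_{d_iu}$. Those points are within $\varepsilon^2$ of the points $y_{k-1}^{t_a}(d_iu)$. The weights at $u$ and at $d_iu$ are the same, so the average of the latter points is $y'_{k-1}(d_iu)$. Hence $\partial_iy'_k(u)$ is within $C\varepsilon^2$ of $y'_{k-1}(d_iu)$. In the same way, $e_jy_k'(u)$ is within $C\varepsilon^2$ of $e_jg_k(u)$. Thus $y'$ has defect at most $C\varepsilon^2$, where $C$ does not depend on the partition of unity.

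\emph{Step 4: iteration.} Fix one value of $C$ for the two estimates on $y'$. Shrink $K$ until the defect of $y^\circ$ is at most $\varepsilon_0$, where $\varepsilon_0\le\rho$, $C\varepsilon_0\le1/2$ and $2C\varepsilon_0\le\rho$. Each application of Steps 2 and 3 then halves the bound on the defect, and the total displacement is at most $2C\varepsilon_0\le\rho$. A sufficiently small closed neighborhood of a compact subset of $X_j$ is complete. The iterates therefore converge uniformly to a solution of \eqref{eq:sys} over $K$.
\end{proof}

\subsection{The Descent Theorem}

\begin{thm}\label{thm:descent}
For every Lie $n$-groupoid $X$, the $n$-stack $[X]$ is condensed.
\end{thm}

\begin{proof}
Fix $U\to S$ as in Lemma \ref{lem:crit}. For closed $K\subseteq S$, put $A_k=C(U_k|K,X)$ and
$$\Des(K)=\int_{[k]\in\Delta_{\mathrm{inj}}}A_k^{\Delta^k}.$$
By \eqref{eq:prof}, this Kan complex is a model for $\holim[X](U_\bullet|K)$. In particular, $\Des$ is an $n$-truncated sheaf on the closed subsets of $S$, for the open cover topology. A vertex $f$ of $\Des(K)$ is a family of maps $f_k:U_k|K\to X_k$, $k\ge0$, commuting with faces.

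Let $\Cone_f(K)$ be the simplicial set whose $m$-simplices are the compatible families
$$y_k:U_k|K\to\Hom(\Delta^m\star\Delta^k,X),\qquad k\ge-1,$$
which restrict to $f_k$ on $\Delta^k$. We claim that it is a model for the homotopy fiber of $C(K,X)\to\Des(K)$ over $f$. Indeed, it is the limit of a tower which starts with $C(K,X)$, and whose $k$-th map is pulled back from the Kan fibration of slices
$$(A_k)_{/f_k}\to(A_k)_{/f_k|\partial\Delta^k}.$$
The usual path space model of the homotopy fiber is the limit of the same tower, formed with the alternative slices of \cite[Section 4.2.1]{HTT}. The natural comparison between the two kinds of slice is an equivalence \cite[Proposition 4.2.1.5]{HTT}, which proves the claim.

A map $\partial\Delta^m\to\Cone_f(K)$ gives a family $(g_k)$ as in Proposition \ref{prop:cone}, with $K$ in place of $S$. For $m=0$ the family is $f$ itself. By that proposition, the map extends to $\Delta^m$ over a neighborhood of any given point $t\in K$. So the colimit of $\Cone_f(K')$, over the closed neighborhoods $K'$ of $t$ in $K$, is a contractible Kan complex.

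Filtered colimits commute with homotopy fibers. As $K$, $f$ and $t$ were arbitrary, the map $C(-,X)\to\Des$ is a local weak equivalence. Its target is an $n$-truncated sheaf, so it induces an equivalence $[X](S)\simeq\Des(S)$. Now apply Lemma \ref{lem:crit}.
\end{proof}

\subsection{Mapping Stacks}

\begin{cor}\label{cor:map}
Let $\X$ be an $n$-stack with a representable map to $[X]$, for some Lie $n$-groupoid $X$. Then $\X$ is condensed. For every $n$-stack $\Y$, the stack $\Map(\Y,\X)$ is condensed, and
$$\Map(\Y^\natural,\X^\natural)\simeq\Map(\Y,\X).$$
In particular, the functor $(-)^\natural$ is fully faithful on such stacks $\X$.
\end{cor}

\begin{proof}
The fiber of $\X(S)\to[X](S)$ over a point is the set of sections of a space over $S$. Sections descend along surjections of compact spaces, so $\X$ is condensed by Theorem \ref{thm:descent}. The remaining assertions hold because sheafification is a left adjoint which preserves finite products.
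\end{proof}

This applies, for instance, to the quotient stack of any continuous action of a Lie groupoid on a space. For these targets and compact sources, we can remove the cofibration and finiteness hypotheses from the gluing theorem in \cite[Section 5.1]{No}.

\begin{cor}
Let $\X$ be as above, let $A\to Y$ be a closed embedding of compact spaces, and let $A\to Z$ be any map to a compact space. Then
$$\Map(Y\sqcup_AZ,\X)\simeq\Map(Y,\X)\times_{\Map(A,\X)}\Map(Z,\X).$$
\end{cor}

\begin{proof}
The surjection $Y\sqcup Z\to Y\sqcup_AZ$ is a proper cover. Its equivalence relation is the union of the diagonal, two copies of $A$, and $A\times_ZA$, and this finite union is again a proper cover. Hence $Y\sqcup_AZ$ is the pushout in condensed sets. A pushout of sheaves of sets along a monomorphism is a homotopy pushout, so Corollary \ref{cor:map} applies.
\end{proof}

\begin{cor}
Suppose that a Lie groupoid $X$ acts on a space $P$, and that $P\to S$ is an invariant map to a compact space for which $X_1\times_{X_0}P\to P\times_SP$ is a homeomorphism. If some compact subset of $P$ maps onto $S$, then $P\to S$ has local sections.
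\end{cor}

\begin{proof}
Let $U$ be the compact subset. The pullback of $P$ to $U$ has a section, so it is a principal bundle, and it carries a descent datum. By Theorem \ref{thm:descent}, this datum comes from a locally trivial bundle over $S$. A section of that bundle over a closed set $K$ gives a map $U|K\to P$ over $S$ which is constant on fibers, and hence a section of $P$ over $K$.
\end{proof}

\subsection{Bundles of Smooth Manifolds}

Diffeomorphism groups are not Banach Lie groups, but for them a linear version of the argument suffices. We include it for comparison with the next section.

\begin{prop}
For a closed smooth manifold $M$, the stack $\BB\Diff(M)$ is condensed.
\end{prop}

\begin{proof}
Let $c$ be a cocycle on a profinite cover $U\to S$, and let $\omega\in U$ lie over $s$. Embed $M$ in $\R^q$ by a map $\iota$, with tubular retraction $\pi$. For $w:U\to C^\infty(M,\R^q)$, put
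$$\delta_j(w)=\sup_{(u,u')\in U_1}\|w(u')-w(u)\circ c(u,u')\|_{C^j}.$$
Extend $u\mapsto\iota\circ c(\omega,u)$ from the fiber over $s$ to $U$, and multiply by a bump function on $S$ at $s$. For any $\varepsilon>0$, this produces $w_0$ with $w_0(\omega)=\iota$ and $\delta_1(w_0)\le\varepsilon/2$.

Suppose that $\delta_j(w_{j-1})\le2^{-j}\varepsilon$. Over $t\in S$, choose a base point $\omega_t$. The map $u\mapsto w_{j-1}(\omega_t)\circ c(\omega_t,u)$ on that fiber has defect zero, and it is within $2^{-j}\varepsilon$ of $w_{j-1}$ in the $C^j$ norm. Extend these maps and patch them linearly, as in Step 3 above. This gives $w_j$ with
$$\|w_j-w_{j-1}\|_{C^j}\le2^{1-j}\varepsilon,\qquad\delta_{j+1}(w_j)\le2^{-j-1}\varepsilon.$$
The $w_j$ converge uniformly in every $C^r$ norm. The limit satisfies $w(u')=w(u)\circ c(u,u')$ and $\|w(\omega)-\iota\|_{C^1}\le2\varepsilon$. For small $\varepsilon$, the map $b(u)=\pi\circ w(u)$ is a diffeomorphism when $u=\omega$. It is therefore one for all $u$ over $s$, and so for all $u$ over a neighborhood of $s$. This solves \eqref{eq:cobound}.
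\end{proof}

\section{The Stack of Topological Manifolds}\label{sec:man}

\subsection{Bundles with Small Structure Group}

Fix an odd integer $d\ge5$ and put $D=[-3,3]^d$. For a closed box $Q\subset\R^d$, let $G_Q$ be the group of homeomorphisms of $\R^d$ which are the identity outside $Q$. It is contractible, by the Alexander trick.

Let $\Gamma_k$ be the prism graph with $2k$ vertices, consisting of two $k$-gons with corresponding vertices joined. Draw it in the $(x_1,x_2)$-plane using concentric regular polygons of radii $1$ and $1+1/k$. Its edges have length $O(1/k)$.

The class of $\Gamma_k$ is nonzero modulo the AS and IHX relations. Indeed, by Penrose's formula, the $\mathfrak{so}(3)$ weight of a planar trivalent graph is a nonzero multiple of the number of its edge $3$-colorings \cite{BN}. The prism has such a coloring: use two colors alternately along a Hamiltonian cycle, and the third color elsewhere.

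Apply Theorem \ref{thm:wat} to $\Gamma_k$, for large $k$. For each vertex $v$ we obtain a handlebody $V_v\subset(-2,2)^d$ of diameter $O(1/k)$, and a principal bundle $P_v\to B_v$ over a sphere of positive dimension. Its structure group $H_v$ consists of the diffeomorphisms supported in $V_v$. Since the $V_v$ are disjoint, the groups $H_v$ commute. Put
$$H=\prod_vH_v\subset G_D,\qquad P=\prod_vP_v,\qquad B=\prod_vB_v.$$
We add a subscript $k$ to these three symbols when $k$ varies. The point of the construction is that \emph{every} element of $H_k$ moves points by at most $O(1/k)$.

\begin{dfn}
Let $H\to G$ be a homomorphism of topological groups. A \textbf{trivialization of $P$ in $G$} is a map $\tau:P\to G$ with $\tau(ph)=\tau(p)h$ for all $h\in H$.
\end{dfn}

Trivializations in $G_D$ exist, since $G_D$ is contractible. The next proposition says that they cannot be small.

\begin{prop}\label{prop:big}
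For all large $k$, there is no trivialization $\tau$ of $P$ in $G_D$ such that every $\tau(p)$ moves all points by less than $1/4$.
\end{prop}

\begin{proof}
Suppose that $\tau$ is such a trivialization. Call a vertex $v$ \emph{left} if $V_v\subset\{x_1<-1/2\}$, \emph{right} if $V_v\subset\{x_1>1/2\}$, and \emph{middle} otherwise. Accordingly, write
$$H=H_l\times H_0\times H_r,\qquad P=P_l\times P_0\times P_r,\qquad B=B_l\times B_0\times B_r.$$
For large $k$, both $B_l$ and $B_r$ have positive dimension.

\emph{Step 1: separating left from right.} Fix points of $P_l$ and $P_r$ and restrict $\tau$ accordingly. This gives an $H_0$-equivariant map $\tau_0:P_0\to G_D$. Let $G_l$ and $G_r$ be the groups of the boxes $D\cap\{x_1\le-1/4\}$ and $D\cap\{x_1\ge1/4\}$. They commute with each other. For $h\in H_l$ and $p_0\in P_0$ over $b_0\in B_0$, put
$$\theta_l(b_0,h)=\tau_0(p_0)\,h\,\tau_0(p_0)^{-1}.$$
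This depends only on $b_0$, because $H_0$ commutes with $H_l$. It lies in $G_l$, because $\tau_0$ moves points by less than $1/4$.

So $\theta_l$ is a continuous family of homomorphisms $H_l\to G_l$, and it induces from $P_l$ a principal $G_l$-bundle over $B_l\times B_0$. Since $G_l$ is contractible, this bundle is trivial. That is, there is a map $\sigma_l:P_l\times B_0\to G_l$ with
$$\sigma_l(p_lh,b_0)=\sigma_l(p_l,b_0)\,\theta_l(b_0,h).$$
Define $\theta_r$ and $\sigma_r$ in the same way. Since $G_l$ and $G_r$ commute, the map
$$\tau'(p_l,p_0,p_r)=\sigma_l(p_l,b_0)\,\sigma_r(p_r,b_0)\,\tau_0(p_0)$$
is equivariant for each of $H_l$, $H_0$ and $H_r$. It is therefore a trivialization of $P$ in $G_D$.

\emph{Step 2: the family of smooth structures.} Let $D'$ be a round ball containing $D$ in its interior. Consider the smooth disk bundle $E=P\times_HD'$. The map $[p,x]\mapsto(b,\tau'(p)x)$, where $b$ is the image of $p$, identifies $E$ topologically with $B\times D'$. Thus we obtain a family $(\Sigma_b)_{b\in B}$ of smooth structures on $D'$, standard near the boundary.

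The half-space $\{x_1<1/4\}$ is preserved by $\sigma_l$ and fixed pointwise by $\sigma_r$. Its preimage under $\tau_0(p_0)$ misses all the right handlebodies. So the part of $E$ which corresponds to this half-space, together with its trivialization, is pulled back from the same part of
$$(P_l\times P_0)\times_{H_l\times H_0}D',$$
trivialized by $\sigma_l\tau_0$. In other words, over $\{x_1<1/4\}$ the family $\Sigma$ is pulled back from $B_l\times B_0$. Likewise, over $\{x_1>-1/4\}$ it is pulled back from $B_0\times B_r$, and over the intersection of these two sets it is pulled back from $B_0$.

\emph{Step 3: a dimension count.} Put $Y=\Top(d)/O(d)$. As recalled in Theorem \ref{thm:morlet}, the vertical tangent bundle of $\Sigma$, with the trivialization of its underlying microbundle, is classified by a map
$$f:(B\times D',B\times\partial D')\to(Y,*).$$
Form a quotient $Z$ of $B\times D'$ by forgetting the coordinate $b_r$ where $x_1\le0$, and the coordinate $b_l$ where $x_1\ge0$. This is a finite CW complex, and the image of $B\times\partial D'$ is a subcomplex. With $N=\dim B$, we have
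$$\dim Z=N+d-\min(\dim B_l,\dim B_r)<N+d.$$
The three open subsets $\{x_1<0\}$, $\{|x_1|<1/4\}$ and $\{x_1>0\}$ of $Z$ map to $B_l\times B_0$, $B_0$ and $B_0\times B_r$ respectively. By Step 2, the vector bundle and its microbundle trivialization descend to each of these sets, compatibly on the overlaps. Hence $f$ factors through $Z$ up to a homotopy of pairs. It follows that
\begin{equation}\label{eq:zero}
f_*[B\times D',B\times\partial D']=0\quad\text{in }H_{N+d}(Y;\Q).
\end{equation}

On the other hand, by Theorem \ref{thm:morlet} the adjoint $B\to\Omega^d_0Y$ of $f$ corresponds to the classifying map of $E$ under a weak equivalence $B\Diff_\partial(D^d)\simeq\Omega_0^dY$. By Theorem \ref{thm:wat}, it carries $[B]$ to the Hurewicz image of a nonzero class
$$\alpha\in\pi_N(\Omega_0^dY)\otimes\Q=\pi_{N+d}(Y)\otimes\Q.$$
Applying the $d$-fold homology suspension shows that the left side of \eqref{eq:zero} is, up to sign, the Hurewicz image of $\alpha$ in $Y$. This is nonzero by Lemma \ref{lem:hur}, a contradiction.
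\end{proof}

\subsection{Passing to an Arbitrary Manifold}

\begin{prop}\label{prop:any}
Let $M$ be a nonempty compact topological manifold which has dimension $d$, or which has dimension $d+1$ and nonempty boundary. There are homomorphisms $H_k\to\Homeo(M)$, and a neighborhood $\mathcal N$ of the identity in $\Homeo(M)$, such that:
\begin{itemize}
\item[i)] each neighborhood of the identity contains the image of $H_k$ for all large $k$;
\item[ii)] for all large $k$, no trivialization of $P_k$ in $\Homeo(M)$ takes its values in $\mathcal N$.
\end{itemize}
\end{prop}

\begin{proof}
Suppose first that $\dim M=d$. Choose a chart $\R^d\subset M$ and extend the elements of $H_k$ by the identity. Then i) holds.

Let $O=(-4,4)^d\setminus[-2,2]^d$. This is a neighborhood of $\partial D$ on which every $H_k$ acts trivially. Let $\gamma$ be the map of Theorem \ref{thm:ek} for $\partial D\subset O$. For $g\in\Homeo(M)$ near the identity, put
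$$R(g)=\gamma(g|_O)^{-1}g.$$
The map $R$ is continuous and fixes the identity, and $R(g)$ fixes $\partial D$ pointwise. Choose $\mathcal N$ so small that, for $g\in\mathcal N$, the homeomorphism $R(g)$ preserves $D$ and moves its points by less than $1/4$. This choice does not depend on $k$.

Let $\tau$ be a trivialization with values in $\mathcal N$. Since $\tau(ph)|_O=\tau(p)|_O$, the map $R\tau$ is again equivariant. Restricting it to $D$ gives a trivialization in $G_D$ which is forbidden by Proposition \ref{prop:big}. This proves ii).

Now suppose that $\dim M=d+1$, and choose a boundary chart $\R^d\times[0,\infty)\subset M$. Let $h\in H_k$ act by
$$(x,t)\mapsto\Big((1-t)\,h\Big(\frac{x}{1-t}\Big),\,t\Big)\qquad(0\le t<1),$$
and by the identity elsewhere. This defines a continuous homomorphism which does not increase displacement, so i) holds. A trivialization in $\Homeo(M)$ restricts to one in $\Homeo(\partial M)$. So ii) follows from the first case, applied to $\partial M$.
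\end{proof}

\subsection{The Failure of Descent}

\begin{thm}\label{thm:fail}
Let $M$ be a nonempty compact topological manifold of dimension at least five, whose dimension is odd or whose boundary is nonempty. Then $\BB\Homeo(M)$ is not condensed. Moreover, there is a completely regular map $E\to S$ of compact metric spaces, with all fibers homeomorphic to $M$, which is not locally trivial.
\end{thm}

\begin{proof}
We use Proposition \ref{prop:any}, for the appropriate odd $d$. Let $S$ be the one point compactification of $\coprod_kB_k$, where $k$ runs over all large integers. Cover each $B_k$ by finitely many closed sets over which $P_k$ has sections. Let $U$ be the one point compactification of the disjoint union of all these closed sets. Then $U\to S$ is a surjection of compact metrizable spaces, and the only point over $\infty$ is $\infty$.

Write $p(u)\in P_k$ for the value of the chosen section at $u\neq\infty$. Define a cocycle $c:U\times_SU\to\Homeo(M)$ by
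$$p(u')=p(u)\,c(u,u'),\qquad c(\infty,\infty)=1,$$
where we identify $H_k$ with its image. This is continuous at $(\infty,\infty)$ by Proposition \ref{prop:any} i).

Suppose that $b$ solves \eqref{eq:cobound} over a neighborhood of $\infty$. After multiplying on the left by a constant, we may assume that $b(\infty)=1$. For large $k$, the formula
$$\tau(p(u)h)=b(u)h$$
defines a trivialization of $P_k$ in $\Homeo(M)$. It is well defined by \eqref{eq:cobound}, and it is continuous on each member of a finite closed cover of $P_k$. Both factors $b(u)$ and $h$ tend uniformly to the identity as $k\to\infty$. So $\tau$ takes its values in $\mathcal N$ for large $k$, contradicting Proposition \ref{prop:any} ii). By Corollary \ref{cor:cocycle}, the stack $\BB\Homeo(M)$ is not condensed.

Let $E$ be the quotient of $U\times M$ by the closed equivalence relation
$$(u',x)\sim(u,c(u,u')x).$$
It is compact and metrizable, and each $\{u\}\times M$ maps homeomorphically onto a fiber of $E\to S$. If $s'$ is near $s$, then by compactness each point $u'$ over $s'$ is near some point $u$ over $s$. The map $U\times M\to E$ is uniformly continuous, so the homeomorphism $[u,x]\mapsto[u',x]$ moves points only slightly. Thus $E\to S$ is completely regular. A trivialization of $E$ near $\infty$, composed with $U\times M\to E$, would give a solution of \eqref{eq:cobound} there. Hence none exists.
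\end{proof}

\begin{rmk}
The base $S$ is a sequence of products of spheres converging to a point, and $E\to S$ is a bundle away from that point. The theorem applies to all odd dimensional spheres and all closed balls of dimension at least five. Our argument does not treat closed manifolds of even dimension, or dimensions two, three and four. Nor does it decide whether $\Homeo(M)$ is an absolute neighborhood retract.
\end{rmk}

\appendix

\section{Lie $n$-Groupoids}\label{app:lie}

In this appendix, manifolds are smooth, metrizable, and modeled on Banach spaces. A submersion is a map which is locally a projection. Every such manifold has a Finsler metric, whose distance function is locally bi-Lipschitz equivalent to the norm in any chart \cite{Pa2}. We fix one on each manifold.

\begin{dfn}[\cite{He}]\label{dfn:lie}
A \textbf{Lie $n$-groupoid} is a simplicial manifold $X$ for which each horn map
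$$X_j\to\Hom(\Lambda^j_i,X)\qquad(j\ge1,\ 0\le i\le j)$$
is a surjective submersion, and is a diffeomorphism when $j>n$.
\end{dfn}

Each horn space is an iterated fiber product along submersions, so it is a split submanifold of the product of its faces. Lie $1$-groupoids are the nerves of Lie groupoids.

Given a chart $\kappa$, finitely many points $x_a$, and weights $t_a\ge0$ with sum one, write $\beta_\kappa(x_a)=\kappa^{-1}\big(\sum_at_a\kappa(x_a)\big)$.

\begin{lem}\label{lem:est}
Let $X$ be a Lie $n$-groupoid.
\begin{itemize}
\item[(a)] For $j\ge n+2$, the map $X_j\to\Hom(\partial\Delta^j,X)$ is a homeomorphism.
\item[(b)] For each compact $A\subseteq X_j$ there are $\rho,C>0$ with the following property. If $x$ is within $\rho$ of $A$, and the faces of a horn $\lambda$ are within $r\le\rho$ of the corresponding faces of $x$, then $\lambda$ has a filler within $Cr$ of $x$.
\item[(c)] Let $F$ be a smooth map of manifolds. Let $A$ be a compact subset of the domain of a chart $\kappa$, with $F(A)$ in the domain of a chart $\kappa'$. There are $\rho,C>0$ with the following property. If all $x_a$ and $x_a'$ lie within $r\le\rho$ of a point which is within $\rho$ of $A$, then the following averages are defined, and
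\begin{align*}
\dist\big(\beta_\kappa(x_a),\beta_\kappa(x'_a)\big)&\le C\max_a\dist(x_a,x_a'),\\
\dist\big(F\beta_\kappa(x_a),\beta_{\kappa'}(Fx_a)\big)&\le Cr^2.
\end{align*}
The constants do not depend on the weights or on the number of points.
\end{itemize}
\end{lem}

\begin{proof}
For (a), discard one face of the given boundary and fill the resulting horn. The new face has the same boundary as the discarded one, and it has dimension greater than $n$, so the two are equal. The inverse is continuous because the horn map is a diffeomorphism.

By compactness, it suffices to prove (b) and (c) near each point of $A$. For (b), use charts in which the horn map is a projection, and change only the horn coordinate of $x$. These charts are locally bi-Lipschitz, since the horn space is a split submanifold of the product of its faces. The first estimate in (c) follows from convexity of the norm. The second follows from Taylor's formula for $\kappa'F\kappa^{-1}$ at the point $\sum_at_a\kappa(x_a)$: the linear terms average to zero, and the second derivative is locally bounded.
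\end{proof}

\section{Results from the Topology of Manifolds}\label{app:man}

Spaces of embeddings and homeomorphisms carry the compact-open topology. We write $\Top(d)=\Homeo(\R^d)$, and $\Diff_\partial(D^d)$ for the group of diffeomorphisms of the disk which are the identity near the boundary.

\begin{thm}[Edwards--Kirby {\cite[Theorem 5.1]{EK}}]\label{thm:ek}
Let $O$ be an open subset of the interior of a compact manifold $M$, and let $A\subset O$ be compact. There is a continuous map $\gamma$, from a neighborhood of the inclusion in the space of embeddings $O\to M$ to $\Homeo(M)$, which sends the inclusion to the identity and satisfies $\gamma(e)|_A=e|_A$.
\end{thm}

In \cite{EK}, each $e$ is deformed canonically, inside a compact subset of $O$, to an embedding $e'$ which fixes $A$. One takes $\gamma(e)=e\circ(e')^{-1}$, extended by the identity.

The space $\Top(d)/O(d)$ classifies rank $d$ vector bundles equipped with a trivialization of the underlying topological microbundle. Let $E\to B$ be a smooth $D^d$-bundle over a finite complex, trivialized near the boundary. By the Alexander trick, this trivialization extends to a topological one, uniquely up to isotopy. The vertical tangent bundle then determines a map
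$$(B\times D^d,B\times\partial D^d)\to(\Top(d)/O(d),*).$$

\begin{thm}[Morlet; see {\cite{BL}} and {\cite[Essay V]{KS}}]\label{thm:morlet}
For $d\ge5$, this construction induces a weak equivalence
$$B\Diff_\partial(D^d)\to\Omega_0^d\big(\Top(d)/O(d)\big).$$
\end{thm}

\begin{lem}\label{lem:hur}
For odd $d\ge5$, the rational Hurewicz homomorphism of $Y=\Top(d)/O(d)$ is injective.
\end{lem}

\begin{proof}
The space $Y$ is simply connected \cite[Essay V]{KS}, and there is a fiber sequence
$$\STop(d)\to Y\to BSO(d).$$
Since $d$ is odd, the Pontryagin classes identify the rationalization of $BSO(d)$ with a product of Eilenberg--Mac Lane spaces. These classes vanish rationally on $Y$, by the topological invariance of rational Pontryagin classes \cite[Essay V]{KS}. So $Y\to BSO(d)$ is rationally null, and $Y$ is rationally a retract of the connected group $\STop(d)$. The rational Hurewicz homomorphism of a connected $H$-space is injective.
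\end{proof}

Let $\mathcal A_k$ be the rational vector space spanned by the connected trivalent graphs with $2k$ vertices and a cyclic order at each vertex, modulo the AS and IHX relations.

\begin{thm}[Watanabe \cite{Wa}; see also \cite{BW}]\label{thm:wat}
Let $d\ge5$ be odd and let $k$ be large. Let $\Gamma$ be a connected trivalent graph without loops, embedded in the interior of $D^d$, whose class in $\mathcal A_k$ is nonzero. Surgery along $\Gamma$ provides, for each vertex $v$:
\begin{itemize}
\item[i)] a compact handlebody $V_v$ in any prescribed neighborhood of the three edges at $v$, these handlebodies being pairwise disjoint;
\item[ii)] a smooth $V_v$-bundle over the sphere $B_v=S^{(d-3)/2}$, trivialized near the boundary.
\end{itemize}
Insert these bundles into the trivial $D^d$-bundle over $B=\prod_vB_v$. Then the image of $[B]$ in $H_{k(d-3)}(B\Diff_\partial(D^d);\Q)$ is the Hurewicz image of a nonzero element of $\pi_{k(d-3)}(B\Diff_\partial(D^d))\otimes\Q$.
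\end{thm}

Watanabe works with framed bundles. He shows that the class of $B$ is rationally spherical, and that Kontsevich's characteristic class evaluates on it to a nonzero multiple of $[\Gamma]$. Forgetting the framing induces an isomorphism on rational homotopy groups in large degrees, since $\Omega^dO(d)$ has only finitely many nonzero rational homotopy groups. This gives the form stated above.

\end{document}
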